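\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Riemann's inequality for adjoint bundles]
{Riemann's inequality for adjoint bundles and quasi-log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Nqklt}{\operatorname{Nqklt}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ddiv}{\operatorname{div}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

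\begin{abstract}
Let $L$ be a nef and big Cartier divisor on a smooth projective variety $X$ of
dimension $n$. We prove that $h^0(K_X+nL)\geq L^n-C(n)$, where $C(n)$ depends only
on $n$, and that $h^0(K_X+(n+1)L)\geq L^n$. In both inequalities the multiple of $L$
and the coefficient of $L^n$ are optimal. For a nef and log big divisor on a
quasi-log canonical pair, we obtain a lower bound to which every stratum contributes
its degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Let $X$ be a smooth projective variety of dimension $n$ and let $L$ be a very ample
divisor on $X$. The intersection of $n-1$ general members of $|L|$ is a smooth curve
$Y$, say of genus $g$. By Kodaira vanishing, the restriction map
$$
H^0(X,K_X+nL)\to H^0(Y,K_Y+L|_Y)
$$
is surjective. Therefore
$$
h^0(X,K_X+nL)\geq L^n+g-1\geq L^n-1.
$$
This is a form of Riemann's inequality, and its right-hand side involves no invariant
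of $X$ other than the degree. If $L$ is only ample, or nef and big, then $|L|$ may be
empty and the argument cannot start. Basepoint-free theorems, such as the theorem of
Reid--Fukuda type in \cite{fujino-rf}, produce sections of adjoint bundles in this
generality. Their effective versions tell us when sections appear, but not how many
there are.

Our main theorem says that the inequality survives, up to a constant depending only
on the dimension.

\begin{thm}[Riemann's inequality for adjoint bundles]\label{thm-main}
For every positive integer $n$ there is a constant $C(n)$ with the following
property. Let $X$ be a smooth projective variety of dimension $n$, let $L$ be a nef
and big Cartier divisor on $X$, and let $M$ be a Cartier divisor such that
$M-(K_X+nL)$ is pseudo-effective. Then
$$
h^0(X,\mathcal O_X(M))\geq L^n-C(n).
$$
The same conclusion holds if $L$ is a nef $\mathbb Q$-divisor satisfying
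\begin{itemize}
\item[$(*)$] $L^{\dim Z}\cdot Z\geq 1$ for every positive-dimensional subvariety $Z$
through a very general point of $X$.
\end{itemize}
\end{thm}

A nef and big Cartier divisor satisfies $(*)$ by Kodaira's lemma.

\begin{rem}\label{rem-sharp}
Rational normal scrolls have arbitrarily large degree and satisfy
$h^0(K_X+nL)=L^n-1$ and $h^0(K_X+(n-1)L)=0$ (see Example \ref{ex-scroll}). Hence
neither the coefficient of $L^n$ nor the multiple $n$ can be improved. The constant
$C(n)$ can be computed from the proof. We have not been able to show that one can
take $C(n)=1$.
\end{rem}

One more copy of $L$ removes the constant.

\begin{thm}\label{thm-n+1}
Let $X$ be a smooth projective variety of dimension $n$ and let $L$ be a nef and big
Cartier divisor on $X$. Let $M$ be a Cartier divisor such that $M-(K_X+mL)$ is
pseudo-effective for some real number $m\geq n+1$. Then
$$
h^0(X,\mathcal O_X(M))\geq \Bigl(\frac{m}{n+1}\Bigr)^nL^n.
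$$
In particular, $h^0(X,K_X+(n+1)L)\geq L^n$.
\end{thm}

The last inequality is an equality for a hyperplane in $\mathbb P^n$. Since only
pseudo-effectivity is required, both theorems pass to singular varieties and to pairs
by taking a resolution. For instance, a minimal variety of general type with
Gorenstein canonical singularities satisfies $P_{n+1}(X)\geq K_X^n-C(n)$ and
$P_{n+2}(X)\geq K_X^n$.

For quasi-log canonical (qlc) pairs in the sense of \cite{ambro} and
\cite{fujino-rf}, we can count all the strata at once.

\begin{thm}[Riemann's inequality for quasi-log canonical pairs]\label{thm-qlc}
Let $[X,\omega]$ be a projective qlc pair and let $L$ be a Cartier divisor on $X$
which is nef and log big with respect to $[X,\omega]$. Let $M$ be a Cartier divisor
such that $M-(\omega+mL)$ is nef for some real number $m\geq \dim X+1$. Then
$$
h^0(X,\mathcal O_X(M))\geq
\sum_W\Bigl(\frac{m}{\dim W+1}\Bigr)^{\dim W}L^{\dim W}\cdot W
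\geq \sum_W L^{\dim W}\cdot W,
$$
where $W$ runs over the qlc strata of $[X,\omega]$.
\end{thm}

Projective semi-log canonical pairs are qlc by \cite[Theorem 1.1]{fujino-slc}. So, if
$(X,\Delta)$ is a stable pair of dimension $n$ and $L=I(K_X+\Delta)$ is Cartier for a
positive integer $I$, then the single number $h^0(X,(n+2)L)$ bounds the sum of the
$L$-degrees of all irreducible components and all log canonical centers of
$(X,\Delta)$.

Let us compare these statements with earlier work.

\begin{rem}\label{rem-history}
The divisor $K_X+mL$, with $L$ ample, was shown to be free for $m$ quadratic in $n$
by Angehrn and Siu \cite{as}, for $m$ linear in $n$ by Han \cite{han}, and for
$m\geq n+1$, as conjectured by Fujita, by OpenAI \cite{openai}. For effective
freeness on qlc pairs, see \cite{fujino-kollar} and \cite{liu}. Freeness alone gives
no bound that grows with $L^n$.

The closest predecessor of Theorem \ref{thm-main} is due to K\"uchle \cite{kuchle}.
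He bounded the dimension of adjoint linear series by means of multi-point Seshadri
constants, building on \cite{ekl}. That method yields about $L^n$ sections of
$K_X+mL$ once $m$ is of the order of $n^2$.

Fukuma has proposed the bound $h^0(K_X+mL)\geq \binom{m-1}{n}$ for ample $L$ and
$m\geq n+1$ (cf.~\cite{fukuma}). Since $(n+1)^n<e^nn!$, Theorem \ref{thm-n+1} proves
it whenever $L^n\geq e^n$. We do not settle the remaining degrees, and for large $m$
our bound does not have the leading coefficient $L^n/n!$ of the Hilbert polynomial.
\end{rem}

\begin{rem}[On the proof]\label{rem-method}
We show that about $L^n$ very general points impose independent conditions on $|M|$.
To this end we minimize a convex functional on the filtrations of one large linear
system. The functional is modeled on the exponentially weighted invariant from the
theory of optimal degenerations (see \cite{ds}, \cite{han-li}, and \cite{blxz}).
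Deriving convexity from the summation formula for multiplier ideals is an idea from
\cite{xz}, and combining it with a Galois action is in the spirit of \cite{zhuang}.
We claim no originality for the one-point form of the argument; as far as we
understand, it is close to the proof of Fujita's conjecture in \cite{openai}. No
result of \cite{openai} is used.

The new difficulty is that a center of the minimizer might contain more of the points
than its degree allows. We exclude this in Proposition \ref{prop-degree} by comparing
the minimizers for $N$ and $N-1$ points. Adding one point hardly changes the minimum,
so the two minimizers are close. On the other hand, a center containing the new point
and many old ones would force them apart.
\end{rem}

\begin{notation}\label{not-constants}
The letters $c$ and $C$, without subscripts, denote positive constants which depend
only on $n$ and may change from line to line.
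\end{notation}

The paper is organized as follows. Section \ref{sec2} collects facts on valuations,
filtrations, and generic points. Section \ref{sec3} studies the minimizing
filtration. In Section \ref{sec4}, we prove Theorem \ref{thm-main} and deduce
Theorems \ref{thm-n+1} and \ref{thm-qlc}.

The ground field is $\mathbb C$. Varieties and subvarieties are irreducible and
reduced, but a qlc pair may be reducible. We follow \cite{lazarsfeld} for multiplier
ideals and \cite{fujino-rf} for quasi-log structures.

\section{Preliminaries}\label{sec2}

Throughout this section, $X$ is a smooth projective variety of dimension $n\geq 2$.

\begin{say}[Valuations]\label{say-val}
A {\em valuation} is a quasi-monomial real valuation of $\mathbb C(X)$, possibly the
trivial one. Its {\em center} is regarded as a closed subvariety of $X$, and $a(v)$
is its log discrepancy. We use the following facts from \cite{jm}.

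Let $x\in X$ be a closed point. For an ideal $\mathfrak a$, the threshold
$\lct_x(\mathfrak a)$ is the infimum of $a(v)/v(\mathfrak a)$ over the valuations
whose centers contain $x$. An effective $\mathbb R$-divisor $D$ is log canonical (lc)
at $x$ if and only if $v(D)\leq a(v)$ for all these $v$. Since
$\lct_x(D)\geq 1/\mult_xD$, every such $v$ satisfies
\begin{equation}\label{eq-izumi}
v(D)\leq a(v)\mult_xD.
\end{equation}

Let $\pi\colon Y\to X$ be a log resolution of effective divisors $D_1,\dots,D_r$, and
let $E$ be the union of the exceptional locus and the supports of the $\pi^*D_j$. The
valuations that are monomial along the strata of $(Y,E)$ form a finite union of
simplicial cones. On each cone, $a(v)$ and $v(D_j)$ are linear. Every valuation $v$
retracts to such a monomial valuation $v'$, with $v'(D_j)=v(D_j)$ and
$a(v')\leq a(v)$, whose center contains that of $v$.
\end{say}

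\begin{say}[Filtrations]\label{say-fil}
A {\em filtration} of a finite-dimensional vector space $U$ is a function
$F\colon U\to[0,\infty]$, infinite only at $0$, such that
$F^\lambda=\{s\mid F(s)\geq\lambda\}$ is a subspace for every $\lambda$. We define
$F^{>\lambda}$ similarly and put $\gr^\lambda U=F^\lambda/F^{>\lambda}$. A basis
$s_1,\dots,s_r$ is {\em adapted} to $F$ if every $F^\lambda$ is spanned by a subset
of it. The numbers $\lambda_j=F(s_j)$ are then the {\em jumps} of $F$. A basis and a
vector $\lambda\in\mathbb R_{\geq0}^r$ determine a filtration with these jumps. Any
two filtrations have a common adapted basis. For $\mu>0$, we have
\begin{equation}\label{eq-trace}
\sum_je^{-\lambda_j/\mu}=\int_0^\infty\dim(U/F^{>t\mu})\,e^{-t}\,dt.
\end{equation}
\end{say}

We need two known theorems.

\begin{thm}[{Summation formula; see \cite{takagi} and \cite{jow-miller}}]
\label{thm-sum}
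For nonzero ideals $\mathfrak a_1,\dots,\mathfrak a_r$ on a smooth variety and $t>0$,
we have
$$
\mathcal J\bigl((\mathfrak a_1+\dots+\mathfrak a_r)^t\bigr)
=\sum_{t_1+\dots+t_r=t,\ t_j\geq0}
\mathcal J(\mathfrak a_1^{t_1}\cdots\mathfrak a_r^{t_r}).
$$
\end{thm}

\begin{thm}[{\cite[Theorem 3.1]{ekl}}]\label{thm-ekl}
If a nef $\mathbb Q$-divisor on $X$ satisfies $(*)$, then its Seshadri constant at a
very general point is at least $1/n$.
\end{thm}

\begin{say}[Generic tuples]\label{say-generic}
Let $A$ be an ample $\mathbb Q$-divisor on $X$ satisfying $(*)$. We fix a positive
integer $b$ such that $H=bA$ is very ample, and put
$$
V=A^n,\qquad R_j=H^0(X,\mathcal O_X(jH)).
$$
Let $\Bbbk\subset\mathbb C$ be a countable algebraically closed field over which $X$,
$A$, and the countably many closed subsets excluded in $(*)$ are defined. A tuple
$\Gamma=(x_1,\dots,x_k)$ of closed points is {\em generic} if it lies in no proper
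closed subset of $X^k$ defined over $\Bbbk$.

Subtuples and permutations of a generic tuple are generic. A nonzero section defined
over the algebraic closure of $\Bbbk(x_1,\dots,x_{k-1})$ does not vanish at $x_k$.

The group $\Aut(\mathbb C/\Bbbk)$ acts on the scheme $X$, and semilinearly on each
$R_j$. It preserves dimensions, intersection numbers, multiplicities, and log
discrepancies. It acts transitively on generic $k$-tuples, because any two
$\Bbbk$-embeddings of $\Bbbk(X^k)$ into $\mathbb C$ are conjugate. In particular,
every permutation of a generic tuple is induced by an element of this group. We refer
to this as {\em symmetry}.
\end{say}

The next lemma is a variant of the estimates in \cite{kuchle}. We put
$$
\varepsilon_0=\frac1{2n},\qquad C_0=2\varepsilon_0^{1-n}.
$$

\begin{lem}\label{lem-sesh}
Let $(x_1,\dots,x_k)$ be a generic tuple with $1\leq k\leq V$.
\begin{itemize}
\item[(i)] If $k\geq V/2$, then $\min_i\mult_{x_i}s\leq C_0bj$ for every nonzero
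$s\in R_j$.
\item[(ii)] For $j\gg0$ and every real number $0\leq\sigma\leq\varepsilon_0bj$, the
sections with multiplicity greater than $\sigma$ at all $x_i$ have codimension at
least $k\sigma^n/n!$ in $R_j$.
\item[(iii)] If $k\leq C_0^{-n}V$, then $A^{\dim Z}\cdot Z\geq k$ for every
positive-dimensional subvariety $Z$ containing $x_1,\dots,x_k$.
\end{itemize}
\end{lem}

\begin{proof}
Let $2\leq l\leq k$, and let $\sigma>0$ be a rational number with $\sigma^n(l-1)<V$.
Counting conditions gives an effective divisor $D\sim_{\mathbb Q}A$ with multiplicity
at least $\sigma$ at $x_1,\dots,x_{l-1}$. We can choose it over
$\Bbbk(x_1,\dots,x_{l-1})$, and then it does not contain $x_l$.

Let $\pi$ be the blow-up of the $k$ points, and let $E$ be the sum of the exceptional
divisors. We claim that $\pi^*A-\frac1nE$ is nef. Let $Y\subset X$ be a curve through
exactly $l\geq1$ of the points. After renumbering, its multiplicities there are
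$m_1\geq\dots\geq m_l$. If $l=1$, then $A\cdot Y\geq m_1/n$: by Theorem \ref{thm-ekl}
the Seshadri bound holds at some generic point, and all generic points are conjugate.
If $l\geq2$, the divisor $D$ with $\sigma=1$ gives
$$
A\cdot Y\geq m_1+\dots+m_{l-1}\geq\frac12\sum_im_i.
$$
This proves the claim. It follows that $P=\pi^*A-\varepsilon_0E$ is ample.

Intersecting the strict transform of $\ddiv(s)$ with $P^{n-1}$, we get
$bjV\geq\varepsilon_0^{n-1}\sum_i\mult_{x_i}s$. This gives (i). By Kodaira vanishing
on the blow-up, $R_j$ separates $\lfloor\varepsilon_0bj\rfloor$-jets at all the $x_i$
simultaneously for $j\gg0$. This gives (ii).

In (iii), the case $k=1$ is $(*)$. For $k\geq2$, take $D$ with $l=k$ and
$\sigma=C_0$. The effective divisor $\pi^*D-C_0\sum_{i<k}\pi^{-1}(x_i)$ does not
contain the strict transform of $Z$. We intersect these two with $P^{d-1}$, where
$d=\dim Z$, and obtain
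$$
A^d\cdot Z\geq C_0\varepsilon_0^{d-1}(k-1)\geq2(k-1)\geq k.
$$
\end{proof}

We end this section with an inequality for lattice points. For $\mathbf a\in\mathbb
N^d$, we write $|\mathbf a|$ for the sum of its entries.

\begin{lem}\label{lem-bm}
Let $d,q\geq1$ be integers and let $\beta>0$. Let $B\subset\mathbb N^d$ be a finite
set with $\#B\geq(q\beta)^d/d!$. Let
$\Lambda_0\subset\dots\subset\Lambda_p\subset\mathbb N^d$ be finite sets such that
$\Lambda_j+B+\{0,1\}^d\subset\Lambda_{j+q}$ whenever $j+q\leq p$. Then
$$
\sum_{\mathbf a\in\Lambda_p}|\mathbf a|\geq
d\beta\sum_{j<p}\#\Lambda_j-d(q\beta+1)\,\#\Lambda_p.
$$
\end{lem}

\begin{proof}
Put $y_j=(d!\,\#\Lambda_j)^{1/d}$. The Minkowski sum of $\Lambda_j+[0,1]^d$ and
$B+[0,1]^d$ is contained in $\Lambda_{j+q}+[0,1]^d$. By the Brunn--Minkowski
inequality, $y_{j+q}\geq y_j+q\beta$ if $y_j>0$. Hence
$y_j\leq\max\{y_p-\beta(p-q-j),0\}$. We use this for $j<p-q$, and $y_j\leq y_p$ for
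the other $j$. Comparing the sum with an integral, we get
$$
\sum_{j<p}\#\Lambda_j\leq\Bigl(q+\frac{y_p}{(d+1)\beta}\Bigr)\#\Lambda_p.
$$
Among subsets of $\mathbb R^d_{\geq0}$ of volume $\#\Lambda_p$, the integral of the
sum of the coordinates is smallest on the simplex of size $y_p$. Applying this to
$\Lambda_p+[0,1]^d$ gives
$$
\sum_{\mathbf a\in\Lambda_p}\Bigl(|\mathbf a|+\frac d2\Bigr)\geq
\frac{d}{d+1}\,y_p\,\#\Lambda_p.
$$
The lemma follows from these two inequalities.
\end{proof}

\section{On minimizing filtrations}\label{sec3}

We keep the notation of \ref{say-generic}. Let $p$ be a large integer, and put
$$
\mu=bp,\qquad r=\dim R_p=(1+o(1))\frac{V\mu^n}{n!}.
$$
In this section, the bound implicit in $p\gg0$ and the error terms $o(1)$ may depend
on $X$, $A$, $b$, and the number of points. They never depend on a filtration, a
valuation, or a center.

\begin{defn}\label{def-cost}
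Let $F$ be a filtration of $R_p$ with jumps $\lambda_1,\dots,\lambda_r$. For a
valuation $v$, we write $v\geq F$ if $v(s)\geq F(s)$ for every $s\in R_p$. It is
enough to check this on an adapted basis. For a closed point $x$, we put
$$
\gamma_x(F)=\inf\{a(v)\mid v\geq F\text{ and the center of $v$ contains }x\}
\in[0,\infty].
$$
For a tuple $\Gamma=(x_1,\dots,x_k)$, we put $\gamma_\Gamma=\max_i\gamma_{x_i}$ and
$$
\Phi_\Gamma(F)=\log\Bigl(\frac1r\sum_je^{-\lambda_j/\mu}\Bigr)
+\frac{\gamma_\Gamma(F)}{n+1}.
$$
\end{defn}

\begin{lem}\label{lem-cost}
Let $s_1,\dots,s_r$ be a basis adapted to $F$ and put $D_j=\ddiv(s_j)$.
\begin{itemize}
\item[(i)] For every real $\alpha\geq0$, the set
$\Sigma=\{x\mid\gamma_x(F)\leq\alpha\}$ is Zariski closed. Each of its irreducible
components is the center of a valuation $v\geq F$ with $a(v)\leq\alpha$.
\item[(ii)] We have
$$
\gamma_x(F)=\sup\Bigl\{\sum_jq_j\lambda_j\Bigm|q_j\geq0\text{ and }
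\sum_jq_jD_j\text{ is lc at }x\Bigr\}.
$$
In particular, for a fixed basis, $\gamma_x$ is a convex, positively homogeneous, and
lower semicontinuous function of $\lambda\in\mathbb R^r_{\geq0}$.
\end{itemize}
\end{lem}

\begin{proof}
By \ref{say-val}, it suffices to use monomial valuations on one log resolution of the
$D_j$. Those whose centers contain $x$ form finitely many closed cones, on which
$a(v)$ is a proper function. So the infimum is attained when it is finite. Only
finitely many centers occur, and (i) follows.

In (ii), the inequality $\geq$ holds because
$\sum q_j\lambda_j\leq v(\sum q_jD_j)\leq a(v)$. Put $J=\{j\mid\lambda_j>0\}$. If
$J=\emptyset$, both sides are zero. If $s_j(x)\neq0$ for some $j\in J$, both are
infinite. Otherwise both sides are finite, monotone, and homogeneous on
$\mathbb R_{>0}^J$, hence continuous there. So we may assume that $\lambda$ is
rational.

Choose $l>0$ such that $l/\lambda_j$ is an integer for all $j\in J$. Let $f_j$ be a
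local equation of $D_j$ at $x$, and put $\mathfrak a=(f_j^{l/\lambda_j}\mid j\in J)$.
Then $v\geq F$ if and only if $v(\mathfrak a)\geq l$. Thus
$\gamma_x(F)=l\lct_x(\mathfrak a)$. Let $0<t<\lct_x(\mathfrak a)$. By Theorem
\ref{thm-sum}, there are $t_j\geq0$ with sum $t$ such that
$\sum_{j\in J}(t_jl/\lambda_j)D_j$ has trivial multiplier ideal at $x$. Hence the
supremum is at least $lt$.
\end{proof}

\begin{lem}\label{lem-min}
Let $\Gamma=(x_1,\dots,x_k)$ be generic. Then $\Phi_\Gamma$ has a unique minimizer
$F_\Gamma$. The minimum $\varphi_k$ and the number
$\alpha_k=\gamma_\Gamma(F_\Gamma)$ do not depend on the generic $k$-tuple $\Gamma$.
Every element of $\Aut(\mathbb C/\Bbbk)$ which permutes the $x_i$ preserves
$F_\Gamma$.
\end{lem}

\begin{proof}
Fix a basis of $R_p$. If $\gamma_\Gamma$ is finite, then some $\lambda_j$ is zero,
because some $s_j$ does not vanish at $x_1$. Hence
$\Phi_\Gamma\geq-\log r+\gamma_\Gamma/(n+1)$. Moreover,
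$\lambda_j\leq\gamma_\Gamma\mult_{x_1}s_j$ by \eqref{eq-izumi}. Therefore the
sublevel sets of $\Phi_\Gamma$ in $\mathbb R^r_{\geq0}$ are compact, and there is a
minimum for this basis.

As the basis varies, only finitely many sets
$\{q\mid\sum q_jD_j\text{ is lc at }x_i\}$ occur. To see this, stratify the variety
of bases so that the $D_j$ and the points $x_i$ have a simultaneous log resolution
over each stratum. By Lemma \ref{lem-cost} (ii), only finitely many functions
$\lambda\mapsto\Phi_\Gamma$ occur. So a global minimizer exists.

Take a basis adapted to two minimizers. The second term of $\Phi_\Gamma$ is convex.
The first is strictly convex on every line not parallel to $(1,\dots,1)$. So the two
vectors of jumps differ by a constant. Both have smallest entry zero, and hence they
coincide. The remaining assertions follow from uniqueness and \ref{say-generic}.
\end{proof}

\begin{defn}\label{def-computing}
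A {\em computing family} for $F_\Gamma$ consists of valuations $v_1,\dots,v_k$ such
that $v_i\geq F_\Gamma$, $a(v_i)\leq\alpha_k$, and the center of $v_i$ contains
$x_i$.
\end{defn}

Computing families exist by Lemma \ref{lem-cost} (i). For any of them, we have
\begin{equation}\label{eq-min}
F_\Gamma(s)=\min_iv_i(s)\qquad(s\in R_p).
\end{equation}
Indeed, the right-hand side is a filtration at which $\Phi_\Gamma$ is at most
$\varphi_k$.

We put $c_1=1/(2n+2)$ and $\rho=c_1/C_0$.

\begin{lem}\label{lem-est}
Let $V/2\leq k<V$ and $p\gg0$. Let $\mu\xi_1,\dots,\mu\xi_r$ be the jumps of
$F_\Gamma$, where $\Gamma$ is a generic $k$-tuple.
\begin{itemize}
\item[(i)] We have $0\leq\xi_j\leq C_0\alpha_k$ for every $j$.
\item[(ii)] We have $-C\alpha_k^2\leq\varphi_k\leq-c\,(1-k/V)^2$. In particular,
$\alpha_k>0$.
\item[(iii)] For $0<\delta\leq\varepsilon_0$, at least $\delta^nr/4$ indices satisfy
$\xi_j\leq\delta\alpha_k$.
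\item[(iv)] At least $\rho r$ indices satisfy $\xi_j\geq c_1\alpha_k$.
\item[(v)] We have $\alpha_k\leq C$.
\end{itemize}
\end{lem}

\begin{proof}
Assertion (i) follows from \eqref{eq-izumi} and Lemma \ref{lem-sesh} (i).

The function $g(t)=\Phi_\Gamma(tF_\Gamma)$ satisfies $g(0)=0$ and $g'(1)=0$. Its
second derivative is the variance of the $\xi_j$ for some probability measure, so
$g''\leq C_0^2\alpha_k^2$. This gives the lower bound in (ii).

For the upper bound, put $\theta=1-k/V$. Let $\mu y_1,\dots,\mu y_r$ be the jumps of
the filtration $F_0=\min_i\mult_{x_i}$. Then $y_j\leq C_0$ and
$\gamma_\Gamma(F_0)\leq n$. The proportion of indices with $y_j<\sigma$ is at most
$k\sigma^n/V+o(1)$. Hence the mean of the $y_j$ is at least
$$
\frac n{n+1}\Bigl(\frac Vk\Bigr)^{1/n}-o(1)\geq\frac{n+\theta}{n+1}-o(1)
\geq\frac n{n+1}+c_1\theta.
$$
Using $e^{-y}\leq1-y+y^2/2$ for $y\geq0$, we get
$\Phi_\Gamma(tF_0)\leq-c_1\theta t+C_0^2t^2/2$. We take $t=c_1\theta/C_0^2$ and
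obtain (ii).

If $F_\Gamma(s)>\delta\alpha_k\mu$, then $\mult_{x_i}s>\delta\mu$ for all $i$ by
\eqref{eq-izumi}. So (iii) follows from Lemma \ref{lem-sesh} (ii).

Since $\varphi_k\leq0$, Jensen's inequality shows that the mean of the $\xi_j$ is at
least $\alpha_k/(n+1)=2c_1\alpha_k$. Together with (i), this gives (iv).

Finally, (iii) with $\delta=\min\{\varepsilon_0,1/\alpha_k\}$ gives
$$
0\geq\varphi_k\geq-1+\log(\delta^n/4)+\frac{\alpha_k}{n+1},
$$
and this implies (v).
\end{proof}

The following proposition is the heart of the paper.

\begin{prop}\label{prop-degree}
There is a constant $\Delta_0\geq1$, depending only on $n$, with the following
property. Assume that
\begin{equation}\label{eq-range}
V/2\leq N-1\qquad\text{and}\qquad N\leq V-\Delta_0.
\end{equation}
Let $\Gamma$ be a generic $N$-tuple and let $p\gg0$. Let $Z$ be the center of a
valuation $v\geq F_\Gamma$ with $a(v)\leq\alpha_N$. If $\dim Z>0$, then
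$$
A^{\dim Z}\cdot Z\geq\#(Z\cap\Gamma).
$$
\end{prop}

\begin{proof}
We assume that $V/2\leq N-1$, that $N<V$, and that the conclusion fails. We will
prove that $V-N\leq C$.

Put $k=\#(Z\cap\Gamma)$. By Lemma \ref{lem-sesh} (iii), we have $k>C_0^{-n}V$. We
number the points so that $x_N\in Z$, and put
$$
\Gamma'=(x_1,\dots,x_{N-1}),\quad F=F_\Gamma,\quad G=F_{\Gamma'},\quad
\alpha=\alpha_N,\quad\alpha'=\alpha_{N-1}.
$$
Fix a basis adapted to both $F$ and $G$, with jumps $\mu\xi_j$ and $\mu\xi'_j$
respectively. By Lemma \ref{lem-est}, all $\xi_j$ and $\xi_j'$ lie in $[0,C]$.

\setcounter{step}{0}
\begin{step}\label{d-step1}
We show that $\varphi_N\leq\varphi_{N-1}+C\alpha'/V$.

Consider the filtration $G^+=\min\{G,(\alpha'/n)\mult_{x_N}\}$. It satisfies
$\gamma_\Gamma(G^+)\leq\alpha'$. By Lemma \ref{lem-est} (i), it agrees with $G$ on
the subspace where $\mult_{x_N}\geq nC_0\mu$. This subspace has codimension at most
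$Cr/V$. By \eqref{eq-trace}, passing from $G$ to $G^+$ increases the sum of
exponentials by at most $C_0\alpha'\cdot Cr/V$. The sum for $G$ is at least $cr$.
Hence $\Phi_\Gamma(G^+)\leq\varphi_{N-1}+C\alpha'/V$.
\end{step}

\begin{step}\label{d-step2}
We show that there is a real number $t_0$ with
\begin{equation}\label{eq-close}
\frac1r\sum_j(\xi_j'-\xi_j-t_0)^2\leq\frac{C\alpha'}V.
\end{equation}

Put $w_j=e^{-\xi_j}/\sum_le^{-\xi_l}$ and define $w_j'$ in the same way. Evaluate
$\Phi_{\Gamma'}$ at the filtration with jumps $\mu(\xi_j+\xi_j')/2$. The convexity of
$\gamma_{\Gamma'}$ gives
$$
\varphi_{N-1}\leq\log\sum_j\sqrt{w_jw_j'}+\frac{\varphi_N+\varphi_{N-1}}2.
$$
Therefore
$$
\sum_j\Bigl(\sqrt{w_j}-\sqrt{w_j'}\Bigr)^2=2-2\sum_j\sqrt{w_jw_j'}
\leq\varphi_N-\varphi_{N-1}.
$$
Since $w_j,w'_j\geq c/r$, the $j$-th term on the left is at least
$(c/r)(\log w_j-\log w_j')^2$. Now $\log w_j-\log w'_j=\xi'_j-\xi_j-t_0$ with $t_0$
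independent of $j$. So \eqref{eq-close} follows from Step \ref{d-step1}.
\end{step}

\begin{step}\label{d-step3}
Put $u=\rho/(4n)$ and let $0<\delta\leq u\varepsilon_0/2$. We show that
$$
I_1=\{j\mid\xi_j'\geq c_1\alpha'\text{ and }\xi_j\leq\delta\alpha\}
$$
has at least $c\delta^nr$ elements.

Put $U=G^{c_1\alpha'\mu}$ and $p'=\lfloor up\rfloor$. Consider the subspace
$$
U'=\{s\in R_{p-p'}\mid sR_{p'}\subset U\}.
$$
Let $h\in R_1$ vanish at no point of $\Gamma$. The codimension of $h^{p'}R_{p-p'}$ in
$R_p$ is less than $\rho r$, while $\dim U\geq\rho r$ by Lemma \ref{lem-est} (iv). So
$h^{p'}s\in U$ for some $s\neq0$. Every valuation in a computing family for $G$ takes
the value $0$ on $h$. Hence \eqref{eq-min} shows that $s\in U'$, and $U'\neq0$.

Let $\Bbbk'$ be the algebraic closure of $\Bbbk(x_1,\dots,x_{N-1})$. By Lemma
\ref{lem-min}, $U'$ is stable under $\Aut(\mathbb C/\Bbbk')$, so it is defined over
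$\Bbbk'$. Thus we can choose $s\in U'$ with $s(x_N)\neq0$. Since $x_N\in Z$, we have
$v(s)=0$.

For $s'\in R_{p'}$ and each of the $k$ points $x_i\in Z$, we now have
$$
F(ss')\leq v(s')\leq\alpha\mult_{x_i}s'.
$$
By Lemma \ref{lem-sesh} (ii), the image of $sR_{p'}$ in
$U/(U\cap F^{>\delta\alpha\mu})$ has dimension at least
$k(\delta\mu)^n/n!\geq c\delta^nr$. The dimension of this quotient is $\#I_1$.
\end{step}

\begin{step}\label{d-step4}
Put $C_1=2C_0/c_1$ and $\delta=\min\{u\varepsilon_0/2,\ c_1/(2C_1+2)\}$. By Step
\ref{d-step3} and Lemma \ref{lem-est}, each of the sets
$$
I_1,\qquad I_2=\{j\mid\xi_j'\leq\delta\alpha'\},\qquad
I_3=\{j\mid\xi_j\geq c_1\alpha\}
$$
has at least $cr$ elements. The difference $\xi'_j-\xi_j$ is at least
$c_1\alpha'-\delta\alpha$ on $I_1$, at most $\delta\alpha'$ on $I_2$, and at most
$C_0\alpha'-c_1\alpha$ on $I_3$.

If $\alpha\leq C_1\alpha'$, its values on $I_1$ exceed those on $I_2$ by at least
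$c_1\alpha'/2$. If $\alpha>C_1\alpha'$, its values on $I_1$ exceed those on $I_3$ by
at least $c_1\alpha'$. In both cases, the left-hand side of \eqref{eq-close} is at
least $c\alpha'^2$. Since $\alpha'>0$, we get $\alpha'\leq C/V$. Lemma \ref{lem-est}
(ii) for $N-1$ points now gives
$$
c\Bigl(\frac{V-N+1}V\Bigr)^2\leq-\varphi_{N-1}\leq C\alpha'^2\leq\frac C{V^2}.
$$
\end{step}
Thus $V-N\leq C$, and any larger constant $\Delta_0\geq1$ has the required property.
\end{proof}

The strict gain $\eta$ in the next lemma will be used twice: to show that the centers
are points, and to bring the degree of the final divisor below $n$.

\begin{lem}\label{lem-gain}
Assume \eqref{eq-range}. There is a rational number $0<\eta<1$, depending only on $n$
and $N$, such that the following holds for $p\gg0$. Let $\Gamma$ be a generic
$N$-tuple and let $v_1,\dots,v_N$ be a computing family for $F_\Gamma$. Filter every
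$R_j$ by $F=\min_iv_i$, and put
$$
\Theta_j=\sum_\lambda e^{-\lambda/\mu}\dim\gr^\lambda R_j.
$$
Then
$$
\sum_{j<p}\Theta_j\geq\Bigl(\frac1{n+1}+\eta\Bigr)p\,\Theta_p.
$$
\end{lem}

\begin{proof}
Choose $n+1$ sections in $R_1$ without common zeros. They make $R=\bigoplus_jR_j$ a
finite module over a polynomial ring $S$ in $n+1$ variables, generated in degrees at
most $j_0$, say. For $\lambda\geq0$, the subspaces $F^{>\lambda}\subset R_j$ form a
homogeneous ideal. Let $Q$ be the quotient of $R$ by this ideal.

The module $Q_{\geq j_0}$ is generated in degree $j_0$. Passing to an initial
submodule, we see that it has the Hilbert function of a direct sum of modules
$(S/I)(-j_0)$ with $I$ monomial. For such an $I$, the ratio
$\dim(S/I)_l/\dim S_l$ is non-increasing in $l$. Indeed, a uniformly chosen monomial
of degree $l$ becomes a uniformly chosen monomial of degree $l+1$ if we multiply it by
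the $i$-th variable with probability $(a_i+1)/(l+n+1)$, where $a_i$ is its $i$-th
exponent. By \eqref{eq-trace}, it follows that
\begin{equation}\label{eq-theta1}
\Theta_j\geq\binom{j-j_0+n}n\binom{p-j_0+n}n^{-1}\Theta_p\qquad(j_0\leq j\leq p).
\end{equation}

By \eqref{eq-range}, we have $1-N/V\geq1/(2N)$. So Lemma \ref{lem-est} (ii) gives
$\Theta_p\leq re^{-2\eta_1}$ for some $\eta_1>0$ depending only on $n$ and $N$. By
\eqref{eq-izumi} and Lemma \ref{lem-sesh} (i), the jumps of $F$ on $R_j$ are at most
$C_0\alpha_Nbj$. Since $\alpha_N\leq C$, there is $0<t_1\leq1$, depending only on $n$
and $N$, such that
\begin{equation}\label{eq-theta2}
\Theta_j\geq e^{-\eta_1}\dim R_j\geq e^{\eta_1}\frac{\dim R_j}r\,\Theta_p
\qquad(j\leq t_1p).
\end{equation}
We use \eqref{eq-theta2} for $j\leq t_1p$ and \eqref{eq-theta1} for the other $j$.
This gives
$$
\frac1{p\,\Theta_p}\sum_{j<p}\Theta_j\geq
\frac{1+(e^{\eta_1}-1)t_1^{n+1}}{n+1}-o(1),
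$$
and the lemma follows.
\end{proof}

\begin{prop}\label{prop-isolated}
Assume \eqref{eq-range}. Let $\Gamma=(x_1,\dots,x_N)$ be generic and let $p\gg0$.
Then $F_\Gamma$ has a computing family in which the center of $v_i$ is the point
$x_i$ for every $i$.
\end{prop}

\begin{proof}
Put $F=F_\Gamma$, $\alpha=\alpha_N$, and $\Sigma=\{x\mid\gamma_x(F)\leq\alpha\}$.
This closed set contains $\Gamma$. It is not $X$, because $F$ has a positive jump. By
Lemma \ref{lem-cost} (i), it suffices to show that every $x_i$ is isolated in
$\Sigma$. By symmetry, $d=\dim_{x_i}\Sigma$ does not depend on $i$. We assume that
$d>0$ and derive a contradiction.

\setcounter{step}{0}
\begin{step}\label{i-step1}
We move the points inside $\Sigma$.

Choose a $d$-dimensional component $Z_i$ of $\Sigma$ through $x_i$, and a valuation
$v_i\geq F$ with center $Z_i$ and $a(v_i)\leq\alpha$. The $Z_i$ need not be distinct.
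We filter every $R_j$ by $\min_iv_i$. By \eqref{eq-min} this extends $F$, so we use
the same letter. Fix $h\in R_1$ vanishing at no $x_i$, and identify $s\in R_j$ with
the rational function $s/h^j$. Then $R_0\subset R_1\subset\cdots$ as filtered spaces.

For each jump $\lambda$ of $F$ on $R_p$ and each $i$, the quotient
$$
\{f\in\mathcal O_{X,Z_i}\mid v_i(f)\geq\lambda\}\big/
\{f\in\mathcal O_{X,Z_i}\mid v_i(f)>\lambda\}
$$
is a vector space over $\mathbb C(Z_i)$. Choose finitely many
$e_{i,l}\in\mathcal O_{X,Z_i}$ whose classes form a basis of the span of the image of
$F^\lambda R_p$. We suppress $\lambda$ from the notation. For $s\in F^\lambda R_p$,
we can write
\begin{equation}\label{eq-expand}
s=\sum_l\tilde f_{i,l}(s)\,e_{i,l}+g_i(s),\qquad v_i(g_i(s))>\lambda,
\end{equation}
with $\tilde f_{i,l}(s),g_i(s)\in\mathcal O_{X,Z_i}$ depending linearly on $s$. The
restrictions $f_{i,l}(s)\in\mathbb C(Z_i)$ of the $\tilde f_{i,l}(s)$ are uniquely
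determined. They all vanish if and only if $F(s)>\lambda$.

Now choose a very general point $\Gamma^*=(z_1,\dots,z_N)$ of $\prod_iZ_i$. Then $z_i$
is a smooth point of $\Sigma$, we have $h(z_i)\neq0$, and all the functions in
\eqref{eq-expand} are regular at $z_i$. Since $\prod_iZ_i$ contains the generic tuple
$\Gamma$, the tuple $\Gamma^*$ is generic too. We have
$\Phi_{\Gamma^*}(F)\leq\varphi_N$. Hence $F=F_{\Gamma^*}$, and $v_1,\dots,v_N$ is a
computing family for it.

This has two consequences. First, every permutation of the $z_i$ is induced by a field
automorphism which preserves $\Sigma$, and therefore permutes the pairs $(Z_i,z_i)$
accordingly. Second, Proposition \ref{prop-degree} applies to $\Gamma^*$ and shows
that the reduced union $T=\bigcup_iZ_i$ satisfies
\begin{equation}\label{eq-degT}
A^d\cdot T\geq N.
\end{equation}
\end{step}

\begin{step}\label{i-step2}
For each $i$, choose $u_{i,1},\dots,u_{i,d}\in R_1$ which restrict to local
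coordinates of $Z_i$ at $z_i$. We write $\ord_i$ for the order at $z_i$ of the
restriction of a function to $Z_i$. We order $\mathbb N^d$ first by degree and then
lexicographically. The {\em exponent at $z_i$} of a function is the smallest exponent
in the Taylor series of this restriction.

Let $\eta$ be as in Lemma \ref{lem-gain}, and fix $0<\delta<1$ with
\begin{equation}\label{eq-delta}
(1-\delta)\Bigl(\frac1{n+1}+\eta\Bigr)>\frac1{n+1}.
\end{equation}
Put $\beta=(1-\delta)b$. We claim that there is an integer $q$, depending only on
$\delta$, $d$, $b$, and $N$, with the following property. For each $i$, there is a
finite set $B_i\subset\mathbb N^d$ with $\#B_i\geq(q\beta)^d/d!$ such that every
element of $B_i+\{0,1\}^d$ is the exponent at $z_i$ of some $g\in R_q$ satisfying
\begin{equation}\label{eq-strict}
\ord_ig<\ord_{i'}g\qquad\text{for all }i'\neq i.
\end{equation}

By \eqref{eq-degT}, the degree of $T$ with respect to $H$ is at least $l_0=Nb^d$. A
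general linear projection maps $T$ onto a reduced hypersurface of the same degree in
$\mathbb P^{d+1}$. Hence, for $q'\geq l_0$, the restriction of $R_{q'}$ to $T$ has
dimension at least
$$
\sum_{l=0}^{l_0-1}\binom{q'-l+d}d\geq\frac{Nb^d(q'-l_0)^d}{d!}.
$$
For $\sigma\in\mathbb N$, let $U_{i,\sigma}$ be the image of
$\{g\in R_{q'}\mid\min_{i'}\ord_{i'}g\geq\sigma\}$ in
$\mathfrak m^\sigma_{Z_i,z_i}/\mathfrak m^{\sigma+1}_{Z_i,z_i}$. Filtering by
$\min_{i'}\ord_{i'}$, we see that $\sum_{i,\sigma}\dim U_{i,\sigma}$ is at least the
dimension of the restriction of $R_{q'}$ to $T$. By Step \ref{i-step1},
$\dim U_{i,\sigma}$ does not depend on $i$.

Let $B_i$ be the set of exponents at $z_i$ of those $g\in R_{q'}$ with
$\ord_ig=\min_{i'}\ord_{i'}g<\infty$. Then
$$
\#B_i=\sum_\sigma\dim U_{i,\sigma}\geq\frac{b^d(q'-l_0)^d}{d!}.
$$
Multiply such a $g$ by any squarefree monomial in $u_{i,1},\dots,u_{i,d}$. Multiply
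it further by the $(d+1)$-st power of an element of $R_{N-1}$ which vanishes at all
the points of $\Gamma^*$ except $z_i$. The product satisfies \eqref{eq-strict} and
lies in $R_q$, where $q=q'+d+(d+1)(N-1)$. Taking $q'$ so large that
$q'-l_0\geq(1-\delta)q$, we obtain the claim.
\end{step}

\begin{step}\label{i-step3}
Fix a jump $\lambda$. We order the triples $(\mathbf a,i,l)$, with
$\mathbf a\in\mathbb N^d$, first by $|\mathbf a|$, then by a fixed ordering of the
pairs $(i,l)$, and then lexicographically by $\mathbf a$. Let $j\leq p$, and let
$s\in R_j$ satisfy $F(s)=\lambda$. The {\em initial triple} of $s$ is the smallest
$(\mathbf a,i,l)$ such that the exponent $\mathbf a$ occurs in the Taylor series of
$f_{i,l}(s)$ at $z_i$.

Let $\Lambda_{i,l,j}$ be the set of $\mathbf a$ such that $(\mathbf a,i,l)$ is the
initial triple of such an $s\in R_j$. Then
$$
\sum_{i,l}\#\Lambda_{i,l,j}=\dim\gr^\lambda R_j.
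$$
For $g\in R_q$ and $j+q\leq p$, we have $f_{i,l}(gs)=g|_{Z_i}f_{i,l}(s)$. Suppose that
$s$ has initial triple $(\mathbf a,i,l)$, and that $g$ satisfies \eqref{eq-strict} and
has exponent $\mathbf a'$ at $z_i$. Then $gs$ has initial triple
$(\mathbf a+\mathbf a',i,l)$. Therefore
$$
\Lambda_{i,l,j}+B_i+\{0,1\}^d\subset\Lambda_{i,l,j+q},
$$
and Lemma \ref{lem-bm} applies to each $(i,l)$.

For every $\lambda$ and every initial triple $(\mathbf a,i,l)$ occurring in $R_p$,
choose one section with this initial triple. We obtain a basis $s_1,\dots,s_r$ adapted
to $F$. Put $\lambda_j=F(s_j)$, and let $\tau_j=|\mathbf a|$ be the degree of the
initial triple of $s_j$. We multiply the inequalities of Lemma \ref{lem-bm} by
$e^{-\lambda/\mu}$ and sum over $i$, $l$, and $\lambda$. By Lemma \ref{lem-gain}, we
get
\begin{equation}\label{eq-lower}
\frac1{\mu\Theta_p}\sum_j\tau_je^{-\lambda_j/\mu}\geq
d(1-\delta)\Bigl(\frac1{n+1}+\eta\Bigr)-\frac{d(q\beta+1)}\mu>\frac d{n+1}.
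\end{equation}
The last inequality holds for $p\gg0$ by \eqref{eq-delta}, since $d<n$ and $q$ does
not otherwise depend on $p$ or on the $Z_i$.
\end{step}

\begin{step}\label{i-step4}
We perturb $v_i$ in the directions of $Z_i$.

The valuation $v_i$ is monomial, with positive weights, along a stratum $S_i$ of a log
resolution $(Y,E)$, and $S_i$ maps onto $Z_i$. As $z_i$ is general, there is a point
$y\in S_i$ over $z_i$ at which $S_i\to Z_i$ is smooth and through which no further
component of $E$ passes. The local equations of the components of $E$ through $y$,
together with $u_{i,1},\dots,u_{i,d}$, are part of a regular system of parameters at
$y$. Let $v_{i,t}$ be the monomial valuation with the old weights on the former and
weight $t>0$ on the latter. Its center on $X$ is $z_i$, and
$$
a(v_{i,t})=a(v_i)+td,\qquad v_{i,t}\geq v_i\ \text{ on }\mathcal O_{X,z_i}.
$$

By the definition of $\tau_j$, each $\tilde f_{i,l}(s_j)$ lies in
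$(u_{i,1},\dots,u_{i,d})^{\tau_j}+\mathcal I_{Z_i}$ at $z_i$. Since
$v_i(\mathcal I_{Z_i})>0$, formula \eqref{eq-expand} gives
$$
v_{i,t}(s_j)\geq\lambda_j+t\tau_j
$$
for all $i$ and $j$ when $t$ is small. Let $F_t$ be the filtration with basis $(s_j)$
and jumps $\lambda_j+t\tau_j$. Then $\gamma_{\Gamma^*}(F_t)\leq\alpha+td$, and so
$$
\Phi_{\Gamma^*}(F_t)\leq\varphi_N+
t\Bigl(\frac d{n+1}-\frac1{\mu\Theta_p}\sum_j\tau_je^{-\lambda_j/\mu}\Bigr)+O(t^2).
$$
\end{step}
By \eqref{eq-lower}, this is less than $\varphi_N$ for small $t>0$. This contradicts
the definition of $\varphi_N$.
\end{proof}

\section{Proof of the main theorem}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm-main}]
For $n=1$, the Riemann--Roch theorem gives the result with $C(1)=1$. Let $n\geq2$,
and let $L$ be a nef $\mathbb Q$-divisor satisfying $(*)$. Note that $L$ is big. We
put $C(n)=2\Delta_0+5$, and we may assume that $L^n>C(n)$.

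\setcounter{step}{0}
\begin{step}\label{m-step1}
Put $N=\lfloor L^n-\Delta_0\rfloor$. It is enough to show that
$h^0(X,\mathcal O_X(M))\geq N$. Let $\eta$ be the number in Lemma \ref{lem-gain}.
Recall that it depends only on $n$ and $N$. Adding a small ample $\mathbb Q$-divisor
to $L$, we obtain an ample $\mathbb Q$-divisor $A$ such that $V=A^n\leq L^n+1$ and
$nL-(n-\eta/2)A$ is big. Then $A$ satisfies $(*)$, and \eqref{eq-range} holds.
Moreover,
$$
M-K_X-(n-\eta/2)A\sim_{\mathbb Q}B
$$
for some effective $\mathbb Q$-divisor $B$, because the left-hand side is big.

Choose $b$ and $\Bbbk$ as in \ref{say-generic}, with $M$ and $B$ defined over
$\Bbbk$. Let $\Gamma=(x_1,\dots,x_N)$ be generic. It is disjoint from the support of
$B$. Fix $p\gg0$ and put $F=F_\Gamma$ and $\alpha=\alpha_N$. By Proposition
\ref{prop-isolated}, there is a computing family $v_1,\dots,v_N$ such that the center
of $v_i$ is $x_i$.
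\end{step}

\begin{step}\label{m-step2}
We construct an effective $\mathbb R$-divisor $D\sim_{\mathbb R}\kappa A$, with
$\kappa\leq n-\eta$, which is lc at some point of $\Gamma$ and satisfies
$v_i(D)\geq a(v_i)$ for every $i$.

Let $h\in R_1$ vanish at no $x_i$. Choose a basis $s_1,\dots,s_r$ of $R_p$ adapted
both to $F$ and to the filtration by the subspaces $h^lR_{p-l}$. Let $h^{l_j}$ be the
highest power of $h$ dividing $s_j$, and put
$$
\lambda_j=F(s_j),\qquad w_j=e^{-\lambda_j/\mu}/\Theta_p.
$$
Since $v_i(h)=0$ for all $i$, we have $\sum_{l_j\geq l}w_j=\Theta_{p-l}/\Theta_p$.
Lemma \ref{lem-gain} therefore gives
\begin{equation}\label{eq-divisible}
\sum_jw_j\frac{l_j}p\geq\frac1{n+1}+\eta.
\end{equation}

Put $J=\{j\mid\lambda_j>0\}$. For $j\in J$, the section $s_j$ vanishes on $\Gamma$.
Hence
$$
P_i=\Bigl\{q\in\mathbb R^J_{\geq0}\Bigm|\sum_{j\in J}q_j\ddiv(s_j)
\text{ is lc at }x_i\Bigr\}
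$$
is a compact convex set. Let $P$ be the convex hull of $\bigcup_iP_i$. It is stable
under decreasing coordinates within $\mathbb R^J_{\geq0}$. We regard
$\lambda'\in\mathbb R^J_{\geq0}$ as the filtration with basis $(s_j)$ and with jumps
zero outside $J$. By Lemma \ref{lem-cost} (ii), we have
$\gamma_\Gamma(\lambda')=\max_{q\in P}\langle q,\lambda'\rangle$.

Put $q^*=((n+1)w_j/\mu)_{j\in J}$. The function $\Phi_\Gamma$ is minimal at
$\lambda$, the gradient of its first term there is $-q^*/(n+1)$, and $\gamma_\Gamma$
is convex. Thus
$$
\gamma_\Gamma(\lambda')\geq\alpha+\langle q^*,\lambda'-\lambda\rangle
\qquad(\lambda'\in\mathbb R^J_{\geq0}).
$$
Taking $\lambda'=0$ and $\lambda'=2\lambda$, we get
$\langle q^*,\lambda\rangle=\alpha$. It follows that
$\langle q^*,\lambda'\rangle\leq\gamma_\Gamma(\lambda')$ for all $\lambda'\geq0$. A
point of $\mathbb R^J_{\geq0}\setminus P$ can be separated from $P$ by a linear form
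with non-negative coefficients. Hence $q^*\in P$.

Write $q^*$ as a convex combination $\sum_i\theta_iq^{(i)}$ with $q^{(i)}\in P_i$.
Since $\langle q^{(i)},\lambda\rangle\leq\alpha$, equality holds whenever
$\theta_i>0$. Put
$$
D^{(i)}=\sum_{j\in J}q^{(i)}_j\ddiv(s_j/h^{l_j})\sim_{\mathbb R}\kappa_iA,\qquad
\kappa_i=\sum_{j\in J}q_j^{(i)}b(p-l_j).
$$
By \eqref{eq-divisible},
$$
\sum_i\theta_i\kappa_i\leq(n+1)\sum_{j=1}^rw_j\Bigl(1-\frac{l_j}p\Bigr)\leq n-\eta.
$$
So there is $i_0$ with $\theta_{i_0}>0$ and $\kappa_{i_0}\leq n-\eta$. The divisor
$D=D^{(i_0)}$ is lc at $x_{i_0}$, and
$$
v_i(D)\geq\langle q^{(i_0)},\lambda\rangle=\alpha\geq a(v_i)
$$
for every $i$.
\end{step}

\begin{step}\label{m-step3}
Let $\mathcal I$ be the ideal sheaf of the reduced set $\Gamma$. As the center of
$v_i$ is $x_i$, we have $v_i(\mathcal I)>0$. Choose $l>0$ with
$l\,v_i(\mathcal I)\geq v_i(D)$ for all $i$. For $0<t\ll1$, consider the multiplier
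ideal
$$
\mathcal J=\mathcal J\bigl((X,(1-t)D+B);\ \mathcal I^{lt}\bigr).
$$
The valuations $v_i$ show that $\mathcal J\subset\mathcal I$. The pair
$(X,(1-t)D+B)$ is klt near $x_{i_0}$, so $x_{i_0}$ is an isolated point of the
subscheme defined by $\mathcal J$. We have
$$
M-K_X-(1-t)D-B\sim_{\mathbb R}\kappa'A\qquad\text{with }\kappa'\geq\eta/2,
$$
and $\mathcal I\otimes\mathcal O_X(NH)$ is globally generated. If $ltNb<\eta/2$, then
Nadel vanishing gives $H^1(X,\mathcal O_X(M)\otimes\mathcal J)=0$.

Hence $\mathcal O_X(M)$ has a section which vanishes at every point of $\Gamma$ other
than $x_{i_0}$ and does not vanish at $x_{i_0}$. By symmetry, the same holds with any
$x_i$ in place of $x_{i_0}$.
\end{step}
These $N$ sections are linearly independent. This completes the proof.
\end{proof}

\begin{ex}\label{ex-scroll}
Let $\mathcal E$ be an ample vector bundle of rank $n\geq2$ and degree $d$ on
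$\mathbb P^1$. Let $X=\mathbb P(\mathcal E)$, let $L$ be the tautological divisor, and
let $f$ be a fiber. Then $L^n=d$ and $K_X+nL\sim(d-2)f$. Hence $h^0(K_X+nL)=L^n-1$.
The divisor $K_X+(n-1)L$ is negative on the fibers, so it has no sections.
\end{ex}

It remains to prove Theorems \ref{thm-n+1} and \ref{thm-qlc}.

\begin{proof}[Proof of Theorem \ref{thm-n+1}]
The hypothesis is preserved when $m$ decreases. By approximation, we may therefore
assume that $m$ is rational. Let $\pi\colon X'=X\times\mathbb P^1\to X$ be the
projection, and let $f$ be a fiber of $X'\to\mathbb P^1$. For a positive integer $l$,
put
$$
L'=\frac m{n+1}\pi^*L+lf,\qquad M'=\pi^*M+((n+1)l-2)f.
$$
The divisor $L'$ is the sum of the nef and big Cartier divisor $\pi^*L+f$ and a nef
$\mathbb Q$-divisor, so it satisfies $(*)$. Moreover,
$$
M'-K_{X'}-(n+1)L'\sim_{\mathbb Q}\pi^*(M-K_X-mL)
$$
is pseudo-effective. Theorem \ref{thm-main} in dimension $n+1$ gives
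$$
((n+1)l-1)\,h^0(X,\mathcal O_X(M))\geq
(n+1)l\Bigl(\frac m{n+1}\Bigr)^nL^n-C(n+1).
$$
We divide by $(n+1)l$ and let $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-qlc}]
We use the following properties of a projective qlc pair $[X,\omega]$.
\begin{itemize}
\item[(a)] A nonempty union $X'$ of qlc strata is a qlc pair, whose strata are the
strata of $X$ contained in $X'$. If $M-\omega$ is nef and log big, then
$H^0(X,\mathcal O_X(M))\to H^0(X',\mathcal O_{X'}(M))$ is surjective
(\cite[Theorem 3.8]{fujino-rf}).
\item[(b)] The intersection of two strata is a union of strata
(\cite[Theorem 3.11]{fujino-rf}), and $X$ is seminormal
(\cite[Proposition 4.7]{ambro}).
\item[(c)] If $X$ is irreducible with normalization $\nu\colon X^\nu\to X$, then
$[X^\nu,\nu^*\omega]$ is a qlc pair and
$\Nqklt(X^\nu,\nu^*\omega)=\nu^{-1}(\Nqklt(X,\omega))$
(\cite[Theorem 1.1]{fujino-liu}).
\item[(d)] If $X$ is irreducible and normal, then there is a projective resolution
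$\pi\colon Y\to X$ with $\pi^*\omega\sim_{\mathbb R}K_Y+B_Y+M_Y$. Here $M_Y$ is nef,
the coefficients of $B_Y$ are at most one, the components with negative coefficients
are exceptional, and $\pi(B_Y^{=1})=\Nqklt(X,\omega)$
(\cite[Theorem 1.7]{fujino-slct}).
\end{itemize}

List the strata as $W_1,\dots,W_s$ in order of non-decreasing dimension. Put
$X_i=W_1\cup\dots\cup W_i$ and $X_0=\emptyset$. The divisor $M-\omega$ is nef and log
big. By (a), we have $h^0(X,\mathcal O_X(M))=\sum_i\dim U_i$, where $U_i$ is the space
of sections of $\mathcal O_{X_i}(M)$ vanishing on $X_{i-1}$. Fix $i$, and put $W=W_i$
and $d=\dim W$. It suffices to prove that
\begin{equation}\label{eq-stratum}
\dim U_i\geq\Bigl(\frac m{d+1}\Bigr)^dL^d\cdot W.
\end{equation}
This is clear when $d=0$.

Let $d>0$. Apply (c) to $W$ and (d) to $W^\nu$, and let $g\colon Y\to W$ be the
resulting morphism. Put $M'=g^*M-\lfloor B_Y\rfloor$. Then
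$$
M'-K_Y-mg^*L\sim_{\mathbb R}g^*(M-\omega-mL)+M_Y+\{B_Y\}
$$
is pseudo-effective, and $g^*L$ is nef and big. By Theorem \ref{thm-n+1},
$h^0(Y,\mathcal O_Y(M'))$ is at least the right-hand side of \eqref{eq-stratum}.

By (c) and (d), a section of $\mathcal O_Y(M')$ is a section of $\nu^*\mathcal O_W(M)$
on $W^\nu$ which vanishes over $\Nqklt(W,\omega|_W)$. By (b), this locus contains
$W\cap X_{i-1}$. Outside it, $W$ is normal (\cite[Lemma 3.9]{fujino-rf}). Extend the
section by zero to the other components of the normalization of $X_i$. The result is
constant on every fiber of the normalization map, so it descends to the seminormal
scheme $X_i$. This embeds $H^0(Y,\mathcal O_Y(M'))$ into $U_i$ and proves
\eqref{eq-stratum}.
\end{proof}

\end{document}
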